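# The dissipativity condition $\rho_p<1$ is necessary for boundary stability of quasilinear hyperbolic systems

Claude

*Autonomous unpublished manuscript*

**Abstract.** Coron, Bastin and d'Andréa-Novel proved that a one-dimensional quasilinear hyperbolic system is exponentially stable in $H^2$ if its boundary matrix satisfies $\rho_2(K)<1$. The linearised system needs only the weaker condition $\rho_0(K)<1$. Whether this weaker condition suffices for the nonlinear system has been open. We show that it does not. In fact, for every boundary condition and almost every nonlinearity, $\rho_2(K)<1$ is necessary and sufficient. The same holds for $\rho_p(K)<1$ in $W^{2,p}$ and for $\rho_\infty(K)<1$ in $C^1$.

## 1. Introduction

Consider
$$u_t+F(u)u_x=0\quad(0\le x\le1),\qquad u(t,0)=G(u(t,1)).\tag{1}$$
Here $u\in\mathbb R^n$, the maps $F,G$ are smooth, $G(0)=0$, and $F(0)$ is diagonal with distinct positive entries. Let $\lambda_i(u)$ be the eigenvalue of $F(u)$ near $F_{ii}(0)$, and put
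$$K=G'(0),\qquad \tau_i=1/\lambda_i(0),\qquad c_i=\partial_{u_i}(1/\lambda_i)(0).$$
Thus $c_i\ne0$ means that the $i$-th field is genuinely nonlinear. Writing $r$ for the spectral radius, define
$$\rho_0(K)=\max_{\Theta}r(\Theta K),\qquad \rho_p(K)=\inf_D\|DKD^{-1}\|_{\ell^p\to\ell^p},$$
where $\Theta$ is diagonal unitary and $D$ is diagonal positive.

Let $\|\cdot\|_{m,p}$ be the norm of $W^{m,p}$ ($m\ge2$, $1\le p\le\infty$) or of $C^m$ ($m\ge1$, $p=\infty$). System (1) is *exponentially stable* in this norm if, for some $C,\nu>0$, all small compatible data give global solutions with $\|u(t)\|_{m,p}\le Ce^{-\nu t}\|u(0)\|_{m,p}$.

### Previous results

* For rationally independent $\tau_i$, the linearised system is exponentially stable if and only if $\rho_0(K)<1$ (Silkowski; see [HV]).
* The condition $\rho_p(K)<1$ is sufficient for (1) in $C^1$ (Qin, Zhao and Li; see [Li]), in $H^2$ [CBN], and in $W^{2,p}$ [CN, Theorem 3].
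* One has $\rho_0\le\rho_2$, with equality for $n\le5$. The inequality can be strict for $n\ge6$ [CBN].
* Coron and Nguyen [CN, Theorem 2] constructed particular systems with $\rho_0=\rho_2<1$, and $\rho_\infty$ arbitrarily close to $1$, that are not exponentially stable in $C^m$. These systems are stable in $H^2$.

The questions whether these sufficient conditions can be improved, and whether $\rho_0<1$ suffices, are stated in [CEGGP, §1.2]. To my knowledge, the $C^m$ examples above are the only previous counterexamples.

### New results

Throughout, **$\tau_1,\dots,\tau_n$ are linearly independent over $\mathbb Q$**, as in Silkowski's theorem. We use either of two hypotheses.

**(a)** All $c_i\neq0$, and $K$ is invertible, irreducible, and has at least two nonzero entries in each row.

**(b)** $K$ is arbitrary, and $c_1,\dots,c_n$ are algebraically independent over the field $\mathbb Q(K)$ generated by the entries of $K$.

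**Theorem 1.** *Assume (a) or (b). If (1) is exponentially stable in $\|\cdot\|_{m,p}$, then $\rho_p(K)<1$. Hence (1) is exponentially stable in $W^{2,p}$ if and only if $\rho_p(K)<1$, and in $C^1$ if and only if $\rho_\infty(K)<1$.*

For each $K$, the assumptions with (b) hold for Lebesgue-almost every $(\tau,c)$. So the known sufficient conditions cannot be extended to even one further matrix $K$.

**Theorem 2.** *Assume (a), $\rho_p(K)>1$ and $m-1/p>1$. For every $\delta>0$ there is a smooth solution on some interval $[0,T]$, with $u(0)\in C_c^\infty(0,1)$, such that $\|u(0)\|_{m,p}\le\delta$ and $\|u(T)\|_{m,p}\ge1/\delta$.*

**Example: linearly stable, but Lyapunov unstable in $H^2$.** Let $S$ be the cyclic shift on $\mathbb R^6$, and put
$$W=\begin{pmatrix}0&1&1&1&1&1\\1&0&1&-1&-1&1\\1&1&0&1&-1&-1\\1&-1&1&0&1&-1\\1&-1&-1&1&0&1\\1&1&-1&-1&1&0\end{pmatrix},\qquad K_0=S(1+W).$$
Since $W^2=5$, the matrix $K_0$ is invertible and has norm $1+\sqrt5$. Its entries are $\pm1$. The matrix $P=\frac12(1+W/\sqrt5)$ is an orthogonal projection of rank three, with rows of equal length. Hence $\|DK_0P\|_{HS}=(1+\sqrt5)\|DP\|_{HS}$ for all diagonal $D$, which gives $\rho_2(K_0)=1+\sqrt5$.

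Suppose that also $\rho_0(K_0)=1+\sqrt5$. An extremal eigenvector $\xi$ of $\Theta K_0$ then satisfies $P\xi=\xi$, and its coordinates have equal modulus, say $1$. The matrix $A=\operatorname{Re}(\xi\xi^*)-2P$ satisfies $A=PAP$ and has zero diagonal. So it is orthogonal to the six matrices $a_ja_j^T$, where $a_j$ are the columns of $P$. Their Gram matrix has diagonal entries $1/4$ and other entries $1/20$. They therefore span the six-dimensional space of symmetric forms on $\operatorname{ran}P$, and $A=0$. This is impossible, since $\operatorname{Re}(\xi\xi^*)$ has rank at most two.

We can thus choose $\rho_0(K_0)<\gamma<1+\sqrt5$. With $q_i$ the $i$-th prime, the system
$$\partial_tu_i+(\sqrt{q_i}+u_i)\partial_xu_i=0\quad(1\le i\le6),\qquad u(t,0)=\gamma^{-1}K_0u(t,1)$$
has an exponentially stable linearisation. By Theorem 2 it is Lyapunov unstable in $H^2$. By [CBN], no example with $\rho_0<1$ has fewer equations.

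### Method

Trostorff and Waurick [TW] reduce exponential stability of linear port-Hamiltonian systems to uniform invertibility of $1-MU_t$. There $M$ describes the boundary, and the unitary $U_t$ describes lossless propagation through the interior. Stability is thus decided by the closure of the set of isometries that the interior can produce.

An analogous picture holds for (1). Constant coefficients produce scalar phases, which give $\rho_0$. We show that propagation on arbitrarily small nonlinear backgrounds can simulate the permutation action of any finite solvable group (§§4–6). These actions suffice to attain $\rho_p$ (§§2–3). The idea of separating characteristics by a small background comes from [CN]. In $H^2$ the separated waves must also interfere constructively, and we obtain this from amenability.

## 2. Finite solvable groups attain $\rho_p$

The first lemma uses the mechanism of the quantum Zeno effect.

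**Lemma 3.** *Let $V_1,\dots,V_n\in U(d)$ and $\delta>0$. There are a finite solvable group $Q\subset U(N)$, elements $U_j\in Q$, and an isometry $J:\mathbb C^d\to\mathbb C^N$ with $\|U_jJ-JV_j\|<\delta$.*

*Proof.* Let $\mathcal S$ be the closure of the set of tuples $(J^*U_jJ)_j$, over all finite solvable $Q$, all $U_j\in Q$ and all isometries $J$. It contains $(1,\dots,1)$. Since $\|U_jJ-JV_j\|^2\le2\|J^*U_jJ-V_j\|$, it suffices to prove $(V_j)_j\in\mathcal S$.

Let $\zeta$ be a standard complex Gaussian vector in $\mathbb C^d$. For Hermitian $H$, Wick's formula gives
$$R(H):=\mathbb E\big[e^{\mathrm i(\zeta^*H\zeta-\operatorname{tr}H)}\zeta\zeta^*\big]=1+\mathrm iH+O_d(\|H\|^2).$$
We claim that $(A_j)_j\in\mathcal S$ implies $(R(H_j)A_j)_j\in\mathcal S$. The lemma follows, because $R(H_j/k)^k\to e^{\mathrm iH_j}$.

It is enough to treat $A_j=J^*U_jJ$. Take independent standard complex Gaussians $z_1,\dots,z_M\in\mathbb C^N$. Give $\Omega=Q\times\{1,\dots,M\}$ the uniform probability measure, and set $z(h,k)=hz_k$. Define $J':\mathbb C^d\to L^2(\Omega)$ and unitaries $U_j'$ by
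$$J'\xi=z^*J\xi,\qquad (U_j'f)(h,k)=e^{\mathrm i\theta_j(h,k)}f(U_j^{-1}h,k).$$
Here $\theta_j$ is $z^*JH_jJ^*z-\operatorname{tr}H_j$, rounded to a multiple of $2\pi/M$. The $U_j'$ lie in the finite solvable group $(\mathbb Z/M)^\Omega\rtimes Q$.

For a standard Gaussian $z$ and $\zeta=J^*z$ we have $\mathbb E[z\mid\zeta]=J\zeta$. The law of large numbers therefore gives, almost surely as $M\to\infty$,
$$J'^*J'\to1,\qquad J'^*U_j'J'\to\mathbb E\big[e^{\mathrm i(\zeta^*H_j\zeta-\operatorname{tr}H_j)}\zeta z^*\big]U_jJ=R(H_j)A_j.$$
Replacing $J'$ by the isometry $J'(J'^*J')^{-1/2}$ proves the claim. ∎

**Proposition 4.** *Let $p<\infty$, and let $B$ be a real irreducible matrix indexed by a finite set $I$, with $\rho_p(B)=1$. For every $\delta>0$ there are a finite solvable group $Q$, elements $g_i\in Q$, and $x:Q\to\mathbb R^I$ such that*
$$\sum_{h,i}|x_i(hg_i)-(Bx(h))_i|^p<\delta\sum_{h,i}|x_i(h)|^p.\tag{2}$$

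*Proof. Step 1: matching moments.* This is a separation argument familiar from robust control; compare [Sh]. By irreducibility, the infimum defining $\rho_p(B)$ is attained. The assertion is invariant under diagonal conjugation, so assume $\|B\|_p=1$.

Put $\Delta_i(x)=|(Bx)_i|^p-|x_i|^p$ and $E=\{x:|x|_p=|Bx|_p=1\}$. Suppose $0\notin\operatorname{conv}\Delta(E)$, and choose $b$ with $b\cdot\Delta<0$ on $E$. For small $s>0$ we have $\sum_i(1+sb_i)\Delta_i<0$ on the whole unit sphere. Indeed, near $E$ this follows from $\sum\Delta_i\le0$, and elsewhere $\sum\Delta_i$ is uniformly negative. This would give $\rho_p(B)<1$.

Hence there are finitely many nonzero vectors $x^a$ with
$$\sum_a|(Bx^a)_i|^p=\sum_a|x_i^a|^p=:m_i\qquad(i\in I).$$

*Step 2: matching distributions.* We use a scale-invariant distribution, as in the embezzling states of [DH]. Push the measure $|r|^{-p-1}dr$ on $1\le|r|\le R$ forward by each map $r\mapsto rx^a$, and add the results. As $R\to\infty$, the resulting measure has mass of order $1$ and $p$-th moment of order $\log R$.

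The distributions of $x_i$ and $(Bx)_i$ both have density $m_i|s|^{-p-1}$ on $C\le|s|\le R/C$, for a fixed $C$. Their remaining parts have bounded $p$-th moments. So they can be coupled with $p$-th power cost $O(1)$.

Take $R$ large and normalise the measure. Approximate it in the $p$-Wasserstein metric by the uniform measure on a finite family $(x(s))_{s\in S}$. Optimal couplings of two uniform $|S|$-point measures are given by permutations. We obtain permutations $\pi_i$ of $S$ with
$$\sum_{s,i}|x_i(\pi_is)-(Bx(s))_i|^p<\delta\sum_{s,i}|x_i(s)|^p.\tag{3}$$

*Step 3: passing to a solvable group.* Apply Lemma 3, with error $\delta'$, to the matrices defined by $V_i\mathbf e_{\pi_is}=\mathbf e_s$. Put $g_i=U_i$. For a standard Gaussian $z\in\mathbb C^N$ and $h\in Q$, let $f(h)\in S$ maximise $s\mapsto\operatorname{Re}z^*hJ\mathbf e_s$.

For fixed $h$ these $|S|$ variables are independent and identically distributed, so $f(h)$ is uniform. Also $\|hg_iJ\mathbf e_{\pi_is}-hJ\mathbf e_s\|<\delta'$. Hence $\mathbb P(f(hg_i)\ne\pi_if(h))\to0$ as $\delta'\to0$, uniformly in $h$ and $N$. By (3), for small $\delta'$ the function $x\circ f$ satisfies (2) in expectation. It therefore satisfies (2) for some $z$. ∎

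## 3. Networks

From now on assume $\rho_p(K)\ge1$. For positive diagonal $D$ we have $\rho_p(AD)\le\rho_p(A)\max D_{jj}$. Thus $\rho_p(K\operatorname{diag}(e^{-\mu\tau_j}))$ decreases continuously to zero as $\mu\to\infty$. Choose $\mu\ge0$ at which it equals $1$. If $\rho_p(K)>1$, then $\mu>0$.

For a block triangular matrix, $\rho_p$ is the maximum over the diagonal blocks, because the other blocks can be scaled away. So there is $I\subset\{1,\dots,n\}$ such that
$$B=K_I\operatorname{diag}(e^{-\mu\tau_j})_{j\in I}$$
is irreducible and $\rho_p(B)=1$. Here $K_I$ is the principal submatrix. Under (a) we take $I=\{1,\dots,n\}$.

Given $T>\max\tau_i$ and $t_0\in\mathbb R$, put $t(k)=t_0+k\cdot\tau$. We always require $t(k)\notin\{0,T\}$ for all $k\in\mathbb Z^n$. Give $\mathbb Z^I$ an edge of *type* $i$ from $k$ to $k+\mathbf e_i$. It represents a wave crossing $[0,1]$ in component $i$. The *strip* consists of the vertices with $0<t(k)<T$. An edge is *initial* if it crosses time $0$, and *final* if it crosses time $T$.

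A set of strip vertices is *past-closed* if it contains all predecessors of its vertices that lie in the strip. A *base* is a finite, connected, past-closed set $X$. Each vertex keeps all its incoming and outgoing edges. Edges with both ends in $X$ are *internal*, and the others are left dangling. Every incoming edge is thus internal or initial.

A *network* is a connected covering graph of a base. It inherits times, types and the labels initial, internal and final. Fix $o\in X$ and put $\Pi=\pi_1(X,o)$. Write $X_L$ for the network corresponding to a subgroup $L\subset\Pi$.

A *flow* assigns numbers $v_e$ to the edges so that $v^{\rm out}(g)=K_Iv^{\rm in}(g)$ at every vertex $g$. It is determined by its initial values, which are arbitrary. Its *gain* is its $\ell^p$ norm on the final edges divided by its $\ell^p$ norm on the initial edges.

**Proposition 5.** *There is $C_0$ with the following property. For each $T$ there are $t_0$, a base $X$, and a normal subgroup $L\subset\Pi$ with finite solvable quotient, such that $X_L$ carries a flow of gain at least $e^{\mu T}/C_0$.*

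*Proof.* Given a finite solvable group $Q$ and elements $g_i$, cover the lattice by $\mathbb Z^I\times Q$, with edges $(k,h)\to(k+\mathbf e_i,hg_i)$. It suffices to find a finitely supported flow with the required gain over the strip. We can then restrict to a finite past-closed set containing its projected support, and choose a connected component of the cover with at least the same gain.

*The case $p<\infty$.* Take $Q,g_i,x$ from Proposition 4, and let $\Lambda=\{1,\dots,N\}^I$. On the edge of type $i$ leaving $(k,h)$ put
$$\hat v=e^{\mu t(k)}x_i(hg_i)1_\Lambda(k).$$
Measure all quantities in $L^p(\mathbb R,dt_0;\ell^p)$. If the initial values of $\hat v$ have norm $A$, then by translation in $t_0$ its final values have norm exactly $e^{\mu T}A$. Moreover $A^p$ is comparable to $|\Lambda|\sum|x_i(h)|^p$.

The residual $\hat v^{\rm out}-K_I\hat v^{\rm in}$ on the strip has norm at most $C_T(\delta+1/N)^{1/p}A$. The two terms come from (2) and from the boundary of $\Lambda$. Directed paths in the strip have bounded length. So the flow with the same initial values as $\hat v$ differs from it by at most $C_T'(\delta+1/N)^{1/p}A$, with $C_T'$ independent of $Q$. For small $\delta$ and large $N$, its gain exceeds $e^{\mu T}/2$ on a set of $t_0$ of positive measure.

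*The case $p=\infty$.* Here $\rho_\infty(B)$ is the Perron root of $|B|=(|B_{ij}|)$, so $|B|r=r$ for a positive vector $r$. Free groups are residually finite $2$-groups. Choose a finite $2$-group $Q$ in which the positive words in the $g_i$ of length at most $T/\min\tau_i+2$ are distinct.

Fix a final edge $e$. Each initial edge is joined to $e$ by at most one directed path. If it has type $j$ and tail over $k$, give it the value $e^{\mu t(k)}r_j$ times the sign of the product of entries of $K$ along that path. Give it the value $0$ if there is no path. Then $v_e=e^{\mu t(k')}r_i$, where $e$ has type $i$ and tail over $k'$. This gives the required gain. ∎

**Lemma 6.** *Let $H\subset L\subset\Pi$, where $L$ has finite index and $H$ contains a term of the derived series of $\Pi$. If $X_L$ carries a flow $v$ of gain $\Gamma$, then $X_H$ carries a finitely supported flow of gain at least $\Gamma/2$.*

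*Proof.* Lift a spanning tree to identify $X_H$ with $X_L\times\Sigma$, where $\Sigma=H\backslash L$. Each internal edge of $X_L$ acts on $\Sigma$ by an element of $L$. The action factors through a solvable, hence amenable, group. So $\Sigma$ has finite Følner sets $A$.

Prescribe the initial values $v_e1_A(s)$. On a lifted final edge $(e,s)$, the resulting flow equals $v_e$ whenever all backward paths from $(e,s)$ stay in $X_L\times A$. There are finitely many directed paths in $X_L$. Hence this holds for a proportion of $s\in A$ arbitrarily close to $1$. ∎

## 4. Independence of dilation factors

Write $c_e=c_i$ for an edge $e$ of type $i$. We will see that a wave of slope $s_e$ is dilated by $1+c_es_e$ as it crosses the interval. This leads to the following recursion on a finite network $Y$. Assign independent variables $r_f$ to the initial edges, and set
$$s^{\rm out}(g)=K_Ir^{\rm in}(g),\qquad r_e=\frac{s_e}{1+c_es_e}\quad(e\text{ internal}).\tag{4}$$

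Call a directed path, or its sequence of types, *active* if $K_{j'j}\ne0$ whenever type $j'$ follows type $j$. For $i\in I$, let $\mathcal O_i$ be an active cycle of types through $i$ with least total travel time $T_i$. This cycle is simple. It is also unique. Another one would use the same types, by rational independence, and its first deviation from $\mathcal O_i$ would give a shortcut. Let $\kappa_i\ne0$ be the product of the entries of $K$ around $\mathcal O_i$.

For fixed $i$, give an edge of type $i$ with tail over $k$ the *height* $k\cdot\tau-T_ik_i$. Along an active path, height does not decrease from one edge of type $i$ to the next. It stays constant only if the path follows $\mathcal O_i$. Extending paths at both ends in the lattice, we conclude:

$(\ast)$ *A path whose types follow $\mathcal O_i$ is the only active path between its end edges.*

**Lemma 7.** *Assume (a), or assume (b) and $\kappa_i\neq-1$ for all $i\in I$. If integers $\omega_e$, indexed by the internal edges of $Y$, satisfy $\prod_e(1+c_es_e)^{\omega_e}\equiv1$, then $\omega=0$.*

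*Proof under (b).* Expand the identity as a power series in the $r_f$. Its coefficients are polynomials in $c$ over $\mathbb Q(K)$, so it holds for every $c$. Suppose type $i$ occurs in the support of $\omega$. Specialise to $c_i=1$ and $c_j=0$ for $j\ne i$.

Choose an edge of type $i$ in the support with greatest height. Follow $\mathcal O_i$ backwards from it to an initial edge $f$, and set all initial variables except $r_f$ to zero. By maximality of height, every edge of type $i$ in the support with $s_e\not\equiv0$ lies on the path from $f$ that follows $\mathcal O_i$.

Let $s_0,s_1,\dots$ be the slopes on the internal edges of type $i$ of this path. By $(\ast)$, $s_0$ is a nonzero multiple of $r_f$, and $s_{k+1}=\kappa_is_k/(1+s_k)$. Hence
$$1+s_k=\frac{1+b_{k+1}s_0}{1+b_ks_0},\qquad b_k=\sum_{0\le l<k}\kappa_i^l.$$
The $b_k$ are distinct, because $\kappa_i$ is real and not $0$ or $-1$. The last edge with nonzero exponent therefore contributes a nonconstant factor that cannot cancel. This is a contradiction.

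*Proof under (a). Step 1: two unique paths.* A *walk* from $i$ is a sequence $j_1,j_2,\dots$ with $K_{ij_1}K_{j_1j_2}\cdots$ having no zero factor. Call an infinite walk *rigid* if each prefix is the only walk from $i$ with its multiset of letters and its last letter. We claim that there are two rigid walks from $i$ with different first letters.

Let $V\subset I$ be such that every row of $K$ has a nonzero entry in a column of $V$. Choose a shortest cycle $\mathcal O$ among those reachable from $i$ by walks in $V$. It has no chords. Take a shortest nonempty walk $j_1,\dots,j_l$ in $V$ from $i$ to $\mathcal O$, and continue around $\mathcal O$.

This walk is rigid. Within $V$, the letter $j_a$ with $a<l$ cannot be reached before step $a$, and $\mathcal O$ cannot be reached before step $l$. So a competing walk starts with the same letters up to step $l-1$. Its remainder lies in the chordless cycle and is determined by its last letter. Apply the construction with $V=I$, and then with the resulting first letter removed from $V$. This proves the claim.

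*Step 2: coordinates on cuts.* Order the vertices $g_1,g_2,\dots$ of $Y$ by nondecreasing time. Let $\mathcal C_k$ consist of the edges that are initial or leave one of $g_1,\dots,g_k$, and enter none of these vertices. As coordinates on $\mathcal C_k$ use $r_f$ for initial edges and $s_f$ for the others. We pass from $\mathcal C_k$ to $\mathcal C_{k-1}$ by
$$r^{\rm in}(g_k)=K^{-1}s^{\rm out}(g_k),\qquad 1+c_fs_f=(1-c_fr_f)^{-1},\tag{5}$$
where $f$ runs over the internal edges entering $g_k$. These changes of coordinates are birational.

*Step 3: a factor that cannot cancel.* Suppose $\omega\ne0$. Choose $e$ in its support leaving $g_k$, with $k$ maximal. Read the identity in the coordinates of $\mathcal C_k$, and let $\Sigma$ be the hyperplane $1+c_es_e=0$. Run (5) backwards from a generic point of $\Sigma$. If no denominator vanishes, all other factors in the identity are finite and nonzero there, which is impossible.

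So some $1-c_fr_f$ vanishes identically on $\Sigma$. Take such an $f$ entering $g_j$, with $j\le k$ maximal. The entries of $r^{\rm in}(g_j)$, together with the coordinates of the remaining edges of $\mathcal C_{j-1}$, are local coordinates at a generic point of $\Sigma$. In them, $\Sigma$ is locally $\{r_f=1/c_f\}$. Hence $s_e$ has only one nonzero partial derivative at that point.

By the chain rule, the partial derivative for $f'\in\mathcal C_{j-1}$ is a sum of nonzero terms, one for each active path from $f'$ to $e$. Follow each of the two rigid walks backwards from $e$ until it meets $\mathcal C_{j-1}$. Paths with the same end edges have the same multiset of types, as one sees in $\mathbb Z^I$. By rigidity we reach two distinct edges, each joined to $e$ by exactly one active path. So two partial derivatives are nonzero, a contradiction. ∎

## 5. Estimates for the PDE

We work on $[0,T+1]\times[0,1]$, with initial data in $C_c^\infty(0,1)$. We use the classical existence theorem ([LY]; see [CN, Theorem 1]): for each $M\ge1$, data small in $C^M$ give a unique solution, and $\|u\|_{C^M}\le C\|u(0)\|_{C^M}$. By standard persistence of regularity, a $C^1$ solution with such smooth data is smooth, and depends smoothly on parameters in the data.

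All solutions below have $C^1$ norm less than a fixed small constant. Let $l_i(u)$ be smooth left eigenvectors of $F(u)$ with $l_i(0)=\mathbf e_i^T$. Put $D_i=\partial_t+\lambda_i(u)\partial_x$. The $i$-characteristic from $(t,0)$ reaches $x=1$ at a time $\phi_i(t)$. We call $\phi_i$ the *crossing map*.

The next estimates are classical; compare [J].

**Lemma 8.** *Suppose $|D_iz_i|\le C|z|+f$ for all $i$, and $|z(t,0)|\le C|z(t,1)|+f$, where $f\ge0$ is constant. The $z_i$ may be vector-valued. Then $\|z\|_\infty\le C'(\|z(0)\|_\infty+f)$. If $f=0$, then $\int_\gamma|z_j|\,dt\le C'\|z(0)\|_{L^1}$ for every $i$-characteristic $\gamma$ and every $j\ne i$.*

*Proof.* Multiplying $z$ by $e^{Ax}$, with $A$ large, makes the constant in the boundary inequality small. Integration along characteristics and Gronwall's inequality give the first bound.

If $f=0$, then $\big|\partial_t|z_j|+\partial_x(\lambda_j|z_j|)\big|\le C|z|$. Summing and integrating bounds $\sup_t\|z(t)\|_{L^1}$ and the $L^1$ norms of the boundary traces. Now apply the divergence theorem on one side of $\gamma$. The flux density across $\gamma$ is $|\lambda_j-\lambda_i||z_j|$. ∎

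**Lemma 9.** *Let $0<\ell\le1$, and let $u(0)$ depend on a parameter $\eta$. Suppose its derivatives of order $k$ in $(x,\eta)$ are $O(\ell^{1-k})$ for $1\le k\le M$. Then the same bounds hold for $u$ in $(t,x,\eta)$. They also hold in $(t,\eta)$ for any fixed composition of the maps $\phi_i^{\pm1}$.*

*Proof.* Use induction on $k$. Apply all derivatives $\partial$ of order $k$ in $(t,\eta)$ to $u_x+F(u)^{-1}u_t=0$. Each commutator term is a product of at least two derivatives of $u$, of total order $k+1$. Terms containing a derivative of order $k$ are linear in it, with bounded coefficient. The others are $O(\ell^{1-k})$.

The initial values and the remainders in the differentiated boundary condition are also $O(\ell^{1-k})$. Apply Lemma 8 to $z_i=(l_i(u)\partial u)_\partial$, and recover the $x$-derivatives from the equation.

By the chain rule and Gronwall's inequality, the bounds pass to solutions of $dt/dx=1/\lambda_i(u)$. They are preserved under composition. They are preserved under inversion because $\phi_i'$ is bounded below. ∎

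**Lemma 10.** *Consider sequences of solutions $\bar u,u$ and numbers $\eta\downarrow0$, and put $U=u-\bar u$. Suppose*
$$\|\bar u\|_{C^1}\to0,\quad\|U(0)\|_\infty=O(\eta),\quad\|U(0)\|_{L^1}=o(\eta),\quad\|U_x(0)\|_{L^1}\to0.$$
*Let $t(x)$ and $\bar t(x)$ be the $i$-characteristics of $u$ and $\bar u$ from a point $P=(t^0,x^0)$. Then, uniformly,*
$$U(t,0)=KU(t,1)+o(\eta),\tag{6}$$
$$U_i(t(x),x)=U_i(P)+o(\eta),\tag{7}$$
$$t(x)=\bar t(x)+c_i(x-x^0)U_i(P)+o(\eta).\tag{8}$$

*Proof.* Put $z_i=l_i(u)U$ and $\zeta_i=l_i(u)u_t$. Both families satisfy Lemma 8 with $f=0$. Hence $U=O(\eta)$, which gives (6) and $z=U+o(\eta)$. Along an $i$-characteristic, for $j\ne i$, we also get
$$\int|z_j|=o(\eta),\qquad\int|\zeta_j|=o(1).$$
We have $U_t+F(u)U_x=(F(\bar u)-F(u))\bar u_x$ and $l_j(u)D_iu=(1-\lambda_i/\lambda_j)\zeta_j$. Therefore
$$|D_iz_i|\le C\Big(\|\bar u\|_{C^1}+\sum_{j\ne i}|\zeta_j|\Big)|U|,$$
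which proves (7). Finally,
$$(t-\bar t)'=c_iz_i+O\Big(\sum_{j\ne i}|z_j|\Big)+o(\eta)+o(1)|t-\bar t|.$$
Integration gives (8). ∎

## 6. Small backgrounds produce solvable covers

Fix a base $X$. A *$C^M$-background* is a sequence of triples $(\varepsilon,\bar u,\theta)$, where $\bar u$ solves (1) and
$$\varepsilon\downarrow0,\qquad\|\bar u(0)\|_{C^M}\le\varepsilon,\qquad\theta\to t(o).$$
We suppress the sequence index. The crossing maps of $\bar u$ satisfy $\bar\phi_i(t)=t+\tau_i+O(\varepsilon)$ and $\bar\phi_i'=1+O(\varepsilon)$.

For a path $w$ in $X$, let $\bar\phi_w$ be the composition of crossing maps along $w$, with inverses on reversed edges. For $w\in\Pi$ put $d_w=\bar\phi_w(\theta)-\theta$. By passing to a subsequence, we always arrange that $\varepsilon^{-j}|d_w|$ converges in $[0,\infty]$ for all $w$ and all integers $j\ge0$. Define
$$H_j=\{w\in\Pi:d_w=o(\varepsilon^j)\}.$$

We have $H_0=\Pi$ and $d_{ww'}=d_w+d_{w'}+O(\varepsilon|d_w|)$. Thus $H_j$ is a subgroup, and on it $d$ is additive modulo $o(\varepsilon^{j+1})$. As in the proof of Thurston's stability theorem [Th], it follows that
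$$[H_j,H_j]\subset H_{j+1}.\tag{9}$$

### Pulses

Fix $a\ge1$ and a finite past-closed set $Z$ of vertices of $X_{H_a}$, containing the base vertex. For $g\in Z$, choose a path $w$ from $o$ representing $g$, and set $t_g=\bar\phi_w(\theta)$. Use the empty path for the base vertex.

By the definition of $H_a$, distinct times $t_g$ are separated by at least a constant times $\varepsilon^a$. For an edge $g\to g'$ of type $i$ we have $\bar\phi_i(t_g)-t_{g'}=o(\varepsilon^a)$. We may therefore choose a scale $\ell$ with
$$\varepsilon^{a+1}\le\ell=o(\varepsilon^a),\qquad\bar\phi_i(t_g)=t_{g'}+o(\ell)\quad\text{on all edges within }Z.\tag{10}$$

For an initial edge $e$ of type $i$ entering $g\in Z$, let $x_e$ be the position at time $0$ of the background $i$-characteristic through $(t_g,1)$. Then $1-x_e\to\beta_e:=t(g)/\tau_i\in(0,1)$. For internal edges put $\beta_e=1$. For a final edge leaving $g$, let $x_e$ be the position at time $T$ of the corresponding background characteristic from $(t_g,0)$. Distinct initial edges of one type satisfy $|x_e-x_{e'}|/\ell\to\infty$, and so do distinct final edges of one type.

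Choose profiles $\psi_e\in C_c^\infty(\mathbb R)$ on the initial edges of $Z$. Let $u$ be the solution with
$$u_i(0,x)=\bar u_i(0,x)+\eta\sum_{e\text{ initial of type }i}\psi_e\big(\tau_i(x_e-x)/\ell\big).\tag{11}$$
Assume $\eta>0$ and $\eta/\ell\to\sigma\in[0,\sigma_0]$, where $\sigma_0>0$ is small, depending on $Z$ and the profiles. Define recursively
$$\Phi_e(y)=y+\sigma\beta_ec_e\psi_e(y),\qquad\psi^{\rm out}(g)=K_I\big(\psi_e\circ\Phi_e^{-1}\big)_{e\text{ entering }g}.\tag{12}$$
For an edge $e$ of type $i$, let $\gamma_e(y)$ be the $i$-characteristic of $u$ starting at $(0,x_e-\ell y/\tau_i)$ if $e$ is initial, and at $(t_g+\ell y,0)$ if $e$ leaves $g\in Z$.

**Lemma 11.** *Locally uniformly in $y$, we have $U_i/\eta\to\psi_e(y)$ on $\gamma_e(y)$. If $e$ enters $g'\in Z$, then $\gamma_e(y)$ reaches $x=1$ at time $t_{g'}+\ell\Phi_e(y)+o(\ell)$.*

*Proof.* Lemma 10 applies. By (7), (8) and (10), both assertions for an edge follow from convergence of $U_i/\eta$ at its starting points. For initial edges this convergence follows from (11) and the separation of the $x_e$.

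Proceed through $Z$ in order of time. If the assertions hold for an edge $e$ of type $j\in I$ entering $g$, then
$$U_j(t_g+\ell y,1)/\eta\to\psi_e(\Phi_e^{-1}(y)).$$
For $j\notin I$ the limit is zero. To see this, trace $U_j$ backwards using (6) and (7). Each further boundary time met tends to some $t(k)$ with $k\in\mathbb Z^n$ and $k_j<0$. By rational independence these differ from the times of $X$. So every branch ends at an initial value that vanishes.

Now (6) gives the required convergence on the edges leaving $g$. ∎

### Refining the cover

**Proposition 12.** *Assume the hypotheses of Lemma 7. Let $L\subset\Pi$ be normal with finite solvable quotient. For every $M\ge1$ there are a $C^M$-background and an integer $a\ge1$ with $H_a\subset L$.*

*Proof.* For $L=\Pi$, take $\bar u=0$. We use induction along the derived series of the quotient. It suffices to pass from a subgroup $L$ of finite index, for which the assertion holds for all $M$, to a subgroup $L'$ with $[L,L]\subset L'\subset L$.

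*Step 1: choice of slopes.* On $Y=X_L$, insert in (4) the initial values
$$r_e=\frac{\sigma\alpha_e}{1+\sigma\beta_ec_e\alpha_e}.$$
This is a locally invertible analytic change of variables from $\sigma\alpha$ to $r$. By Lemma 7, for each integer vector $\omega\ne0$, the sum $\sum\omega_e\log(1+c_es_e)$ is a nonzero power series in $\sigma\alpha$. Choose $\alpha$ outside the zero sets of the lowest homogeneous parts of these countably many series.

The resulting functions of $\sigma$ are nonzero and lie in one finite-dimensional space of analytic germs. Their orders of vanishing are therefore bounded. Hence there is $R\ge1$, depending only on $Y$ and $\alpha$, such that
$$J_\omega(\sigma):=\prod_e(1+c_es_e(\sigma))^{\omega_e}-1$$
vanishes to order at most $R$ at $0$, for every $\omega\neq0$.

Take a $C^{\max(M,R+1)}$-background with $H_a\subset L$. Put
$$b=(a+1)M+1,\qquad a'=a+2+bR.$$

*Step 2: the displacement of a loop.* Fix a finite set $\mathcal W\subset\Pi\setminus L'$. Choose $Z$ containing the lifts of these loops from the base vertex. Lift $\alpha$ to $Z$, and choose initial profiles with $\psi_e(y)=\alpha_ey$ for $|y|\le2$. Use (11) with $\eta=\sigma\ell$. For the crossing maps of $u$, set
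$$f_w(\sigma)=\ell^{-1}\big(\phi_w(\theta+\ell)-\theta-\ell\big),\qquad0\le\sigma\le\sigma_0.$$
By Lemma 9, the derivatives of $f_w$ of orders $1,\dots,R+1$ are uniformly bounded.

If $w\in\mathcal W\setminus H_a$, then $\ell f_w=d_w+O(\ell)$. So eventually $\ell|f_w|\ge\varepsilon^{a'}$ for all $\sigma$.

Let $w\in\mathcal W\cap H_a$. Then $w\in L\setminus[L,L]$, so its lift to $Y$ defines a nonzero integer cycle $\omega$. Compare (4) with (12). For small $\sigma_0$, on internal edges and for $|y|\le3/2$, we have
$$\sigma\psi_e(y)=s_e(\sigma)y,\qquad\Phi_e(y)=(1+c_es_e(\sigma))y.$$
The lift of $w$ to $Z$ is closed. Lemma 11, applied along it with inverses on reversed edges, gives $f_w(\sigma)\to J_\omega(\sigma)$ for each $\sigma\in(0,\sigma_0]$. By the derivative bounds and Arzelà–Ascoli, the convergence holds in $C^R[0,\sigma_0]$. So the Taylor polynomial of $f_w$ of degree $R$ at $0$ has a coefficient bounded away from zero.

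*Step 3: a polynomially small perturbation.* Consider the values $\sigma=j\varepsilon^b$, for $1\le j\le R|\mathcal W|+1$. By Lagrange interpolation, each of these Taylor polynomials has modulus at least a fixed multiple of $\varepsilon^{bR}$ at all but at most $R$ of them. The Taylor remainder is $O(\varepsilon^{b(R+1)})$. Hence, for small $\varepsilon$, one choice of $j$ gives
$$|\phi_w(\theta+\ell)-\theta-\ell|\ge\varepsilon^{a'}\qquad\text{for all }w\in\mathcal W.\tag{13}$$
For this choice, (10) gives
$$\|u(0)\|_{C^M}\le\varepsilon+O(\varepsilon^b\ell^{1-M})\le2\varepsilon.$$

The exponent $a'$ does not depend on $\mathcal W$. Exhaust $\Pi\setminus L'$ by finite sets, and for each choose a sufficiently late triple $(2\varepsilon,u,\theta+\ell)$. These triples form a $C^M$-background. By (13), its subgroup $H_{a'}$ lies in $L'$. ∎

## 7. Proof of the theorems

**Transfer of the gain to (1).** Suppose that, for some $C^m$-background, $X_{H_a}$ carries a finitely supported flow $v$ of gain $\Gamma$. Choose $Z$ containing all vertices incident to its support, and fix $0\ne\chi\in C_c^\infty(-1,1)$. In (11) take
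$$\psi_e=v_e\chi,\qquad\eta=A\,\ell^{m-1/p}.$$
Here $A=\sqrt\varepsilon$. If $m-1/p>1$, we may instead let $A$ be any positive constant. In both cases $\eta/\ell\to0$ and $\|\bar u\|_{C^m}=o(A)$.

Put $\tilde v_e=\tau_i^{m-1/p}v_e$ on edges of type $i$. Initial pulses of one type have disjoint supports, and their lower derivatives are negligible. Using the $\ell^p$ norm on $\mathbb R^n$, we obtain
$$A^{-1}\|u(0)\|_{m,p}\to\|\chi^{(m)}\|_{L^p}\,\|\tilde v\|_{\ell^p(\text{initial})}.\tag{14}$$

Since $\sigma=0$, recursion (12) gives $\psi_e=v_e\chi$ on all edges. For a final edge $e$ of type $i$, estimate (8) shows that $\gamma_e(y)$ meets $t=T$ at $x_e-\ell y/\tau_i+o(\ell)$. By Lemma 11,
$$\eta^{-1}U_i(T,x_e-\ell y/\tau_i)\to v_e\chi(y)\qquad\text{uniformly for }|y|\le1.$$
For each type, these intervals in $x$ are eventually disjoint. The $L^p$ norm of the $m$-th derivative is lower semicontinuous under uniform convergence. Therefore
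$$\liminf A^{-1}\|u(T)\|_{m,p}\ge\|\chi^{(m)}\|_{L^p}\,\|\tilde v\|_{\ell^p(\text{final})}.$$
Together with (14), this gives
$$\liminf\frac{\|u(T)\|_{m,p}}{\|u(0)\|_{m,p}}\ge\frac{\Gamma}{C_1},\tag{15}$$
where $C_1$ depends only on $\tau,m,p$.

**Proof of Theorem 1.** Let $\rho_p(K)\ge1$. First assume the hypotheses of Lemma 7. Given $T$, take $X$ and $L$ from Proposition 5, and a $C^m$-background with $H_a\subset L$ from Proposition 12. By (9) and Lemma 6, $X_{H_a}$ carries a finitely supported flow of gain
$$\Gamma\ge e^{\mu T}/(2C_0).\tag{16}$$

The remaining case is (b) with some $\kappa_i=-1$. Take a path following $\mathcal O_i$ from an initial edge to a final edge, and a base containing its vertices. Give its first edge the value $1$ and all other initial edges the value $0$. By $(\ast)$ and $|\kappa_i|=1$, the gain of this flow is bounded below independently of $T$. Use the background $\bar u=0$, for which $H_a=\Pi$.

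In either case, apply (15) with $A=\sqrt\varepsilon$. For every large $T$ we obtain arbitrarily small smooth compatible data with $\|u(T)\|_{m,p}\ge\|u(0)\|_{m,p}/C_2>0$, where $C_2$ is independent of $T$. This excludes exponential stability. The converse implications are the sufficiency theorems of [Li], [CBN] and [CN]. ∎

**Proof of Theorem 2.** Now $\mu>0$, so (16) lets us choose $T$ with $\Gamma/C_1>2\delta^{-2}$. Choose the constant $A$ so that $\|u(0)\|_{m,p}\to\delta/2$, using (14). By (15), every sufficiently late solution in the sequence has the required properties. ∎
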